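\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\mF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hull}{Hull}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]

\title{Profinite diagram rigidity for geometric amalgamations of free groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lafont proved that a simple, thick, 2-dimensional hyperbolic P-manifold is determined by its fundamental group. We show that the finite quotients of this group already determine the space, and that no other virtually compact special group has the same finite quotients. The main tool is a residual finiteness theorem for modules over hyperbolic special groups. It also shows that free groups and closed hyperbolic surface groups are profinitely rigid among virtually compact special groups.
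\end{abstract}

\section{Introduction.}

Lafont \cite{L} showed that a geometric amalgamation of free groups can be recovered from its fundamental group. Here we recover it from the finite quotients of that group, and we allow the competing group to come from a much larger class:

\begin{Thm}[Profinite diagram rigidity]\label{diagram}
Let $G$ be the fundamental group of a geometric amalgamation of free groups. Every virtually compact special group with the same finite quotients as $G$ is isomorphic to $G$. Two geometric amalgamations whose fundamental groups have the same finite quotients are isomorphic as graphs of groups.
\end{Thm}

The virtually compact special groups include all cocompactly cubulated hyperbolic groups \cite{A}, all hyperbolic graphs of free groups with cyclic edge groups \cite{HsW}, and all limit groups \cite{Wi}.

As in \cite{L}, the algebraic statement follows from a topological one. We state it for {\it surface amalgams}. These include Lafont's P-manifolds, but may have non-orientable chambers and attaching maps of any degree. A hat denotes profinite completion.

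\begin{Thm}[Profinite topological rigidity]\label{top}
Let $X$ be a surface amalgam, and let $H$ be a virtually compact special group with $\wh H\cong\wh{\pi_1X}$. Then $H$ is the fundamental group of a surface amalgam, and every surface amalgam with fundamental group $H$ is homeomorphic to $X$.
\end{Thm}

The proof has two further consequences:

\begin{Cor}[Detection of splittings]\label{split}
Among torsion-free hyperbolic virtually compact special groups, being one-ended is determined by the profinite completion. Among the one-ended ones, so is splitting over $\mZ$.
\end{Cor}

\begin{Cor}[Free and surface groups]\label{free}
Let $G$ be a finitely generated free group or a closed hyperbolic surface group. If $H$ is virtually compact special and $\wh H\cong\wh G$, then $H\cong G$.
\end{Cor}

Wilton \cite{W1,W2} proved the second corollary when $H$ is a limit group or a hyperbolic graph of free groups with cyclic edge groups; see also Morales \cite{Mo}. Within the latter class, Ascari and Fruchter \cite{AF} proved rigidity for free products of free and surface groups. Jaikin-Zapirain, Souza and Zalesski \cite{JSZ} showed that the completion detects free splittings of subgroup separable graphs of virtually free groups with virtually cyclic edge groups. Decompositions of 3-manifolds were detected by Wilton and Zalesskii \cite{WZ2} and by Wilkes \cite{Wk}. As far as we know, Theorem \ref{diagram} is new even when both groups come from geometric amalgamations.

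Lafont finds the chambers and branching geodesics in the boundary at infinity. We find them in $H^2(G;\mF_2G)$, as classes with large stabilizers. Most of the work goes into showing that completing this module creates no new orbits of such classes.

\section{Some preliminaries.}

\begin{Def}
Take finitely many circles, the {\it branching circles}, and a non-empty finite collection of compact connected surfaces with non-empty boundary and negative Euler characteristic, the {\it chambers}. Attach each boundary component to one of the circles by a covering map. The result is a {\it surface amalgam} if it is connected and the degrees of the attaching maps add up to at least three on each circle.
\end{Def}

A surface amalgam is a bipartite graph of spaces. When all attaching maps have degree one, the associated graphs of groups are the {\it geometric amalgamations of free groups}. We read the direct limit in \cite{L} as the fundamental group of the graph of groups, since that is the fundamental group of the space.

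A group is {\it virtually compact special} if a subgroup of finite index is the fundamental group of a compact special cube complex (with two-sided hyperplanes). Let $\cH$ be the class of non-trivial torsion-free hyperbolic groups of this kind. Surface amalgams are locally CAT($-1$), and their fundamental groups are one-ended members of $\cH$ \cite{L,HsW,A}. We use the following facts.

\begin{itemize}
\item[(S1)] If $Q$ is compact and special, then $\pi_1Q$ embeds as a virtual retract in a right-angled Artin group with one generator for each hyperplane of $Q$. A loop maps to the word of hyperplanes that it crosses \cite{HW}.
\item[(S2)] Quasiconvex subgroups of $G\in\cH$ are separable and virtually compact special \cite{HW}. Hence their closures in $\wh G$ are their own completions.
\item[(S3)] A virtually compact special group $G$ is good: $G$ and $\wh G$ have the same cohomology with finite coefficients. If $G\in\cH$, then $\wh G$ is torsion-free and contains no $\wh\mZ^2$ \cite{WZ1}.
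\end{itemize}

\begin{Lem}\label{hyp}
If $G\in\cH$, $H$ is virtually compact special, and $\wh H\cong\wh G$, then $H\in\cH$.
\end{Lem}

\begin{proof}
The group $H$ embeds in $\wh G$, so is torsion-free. A subgroup $\mZ^2\le H$ would be a virtual retract \cite{Mi}, and its closure would be $\wh\mZ^2$. A virtually compact special group without $\mZ^2$ is hyperbolic \cite{Ge}.
\end{proof}

We next recall Bowditch's JSJ tree, with the edges between non-cyclic vertices subdivided. For $h\ne1$ in $G$, let $n(h)$ be the supremum over $j\geq 1$ of the number of ends of the pair $(G,\langle h^j\rangle)$. This is the number of components of the complement of the two fixed points of $h$ in $\partial G$.

\begin{Thm}[Bowditch \cite{B}, Swarup \cite{Sw}]\label{jsj}
Let $G$ be a one-ended torsion-free hyperbolic group. Then $\partial G$ is locally connected. If $G$ is not a closed surface group, it acts minimally and cocompactly on a bipartite tree $T_G$, possibly a point, with infinite cyclic edge stabilizers and quasiconvex vertex stabilizers, such that:
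\begin{enumerate}
\item The vertices of one class, the {\em cyclic} vertices, have finite valence at least two. Their stabilizers are pairwise distinct maximal cyclic subgroups.
\item The other vertices have non-abelian stabilizers, and are either {\em rigid} or {\em surface} vertices. The stabilizer of a surface vertex is the fundamental group of a compact surface with boundary, and the incident edges correspond to the boundary lines of its universal cover.
\item If $h\neq1$ fixes a cyclic vertex, then $n(h)$ is its valence. If $h$ fixes a surface vertex and no edge, then $n(h)=2$. Otherwise $n(h)=1$.
\end{enumerate}
\end{Thm}

A cyclic vertex is {\it thick} if its valence is at least three. For a surface amalgam, $T_G$ is the Bass--Serre tree of the decomposition into circles and chambers (see \cite{Ma,DST}), so it has only thick and surface vertices.

We can now deduce the first theorem from the second.

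\begin{proof}[Proof of Theorem \ref{diagram}]
Finitely generated groups with the same finite quotients have isomorphic completions, so Theorem \ref{top} gives the first assertion. For the second, it gives a homeomorphism between the two surface amalgams. This preserves the non-manifold locus, which is the union of the branching circles, and so induces an isomorphism of graphs of groups.
\end{proof}

\section{Quasiconvex modules.}

In this section and the next, $Q$ is a compact special cube complex with hyperbolic fundamental group $G$, and $\Gamma$ is the 1-skeleton of its universal cover. Fix an integer $\delta\ge1$ such that triangles in $\Gamma$ are $\delta$-slim. Subsets of $\Gamma$ are sets of vertices, $N_r$ denotes the closed $r$-neighborhood, and $(\cdot|\cdot)_x$ is the Gromov product.

We call a set {\it convex} if it is $2\delta$-quasiconvex. Examples are the union $\Hull(S)$ of all geodesics between points of $S$, and $N_r(Y)$ when $Y$ is $r$-quasiconvex. There is a constant $\kappa=\kappa(\delta)$ such that any nearest point projection $\pi$ to a convex set $Y$ satisfies:
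\begin{itemize}
\item[(P1)] $(y|u)_{\pi u}\le\kappa$ for all $y\in Y$ and $u\in\Gamma$;
\item[(P2)] if some geodesic $[u,v]$ misses $N_\kappa(Y)$, then $d(\pi u,\pi v)\le\kappa$.
\end{itemize}
Put $\Delta=2\kappa+2\delta+1$. Replacing $Q$ by a finite cover, we assume that non-trivial elements of $G$ move every vertex more than $\kappa$. Everything below applies equally to subgroups of finite index in $G$, with the same $\Gamma$.

A {\it core} for a quasiconvex subgroup $C$ is a non-empty convex union $Y$ of finitely many $C$-orbits. Any finite union of $C$-orbits lies in a core. We write $\partial Y$ for the set of vertices of $Y$ with a neighbor outside $Y$. The core is {\it sparse} if $d(Y,gY)\ge\Delta$ for all $g\in G-C$. Only finitely many double cosets $CgC$ violate this inequality. By (S2), any core therefore becomes sparse in a finite index subgroup containing $C$, and the same holds with any larger constant in place of $\Delta$.

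Let $k=\mF_2$, and let $M$ be a finitely generated $kG$-module. A {\it gauge} on $M$ is a family of finite subspaces $V_x$, $x\in\Gamma$, which span $M$ and satisfy $gV_x=V_{gx}$. Put
$$V(S)=\sum_{x\in S}V_x,\qquad V_r(S)=V(N_r(S)).$$
We consider finite chains on $\Gamma$ with coefficients in $M$. A chain is {\it $r$-small} if the coefficient of each vertex or edge $\sigma$ lies in $V_r(\sigma)$. The sum of the coefficients of a 0-chain $f$ is written $\eps(f)$, and $f$ is a {\it relation} if $\eps(f)=0$.

\begin{Def}
The finitely generated module $M$ is {\it quasiconvex} if for each $s$ there is a $t$ such that every $s$-small relation supported in a set $S$ is the boundary of a $t$-small 1-chain supported in $N_t(\Hull S)$.
\end{Def}

It suffices to check this for $s=0$, since an $s$-small 0-chain becomes $0$-small when summands of its coefficients are moved along paths of length at most $s$. The condition does not depend on the gauge. It passes to finite direct sums and to subgroups of finite index. We note two more facts.

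\medskip
\noindent{\bf Fact 1:} {\it If $E\subset M$ is a finite submodule and $M/E$ is quasiconvex, then so is $M$.} Indeed, take a gauge with $E\subset V_x$, and lift the 1-chain provided by $M/E$. The error is a relation with coefficients in $E$, which bounds a chain with coefficients in $E$ in the hull of its support.

\medskip
\noindent{\bf Fact 2:} {\it If $M$ is quasiconvex, the $0$-small relations are spanned by those of some bounded diameter.} Indeed, let $f=\partial c$ with $c$ $t$-small. Choose linear maps $\sigma_x$ from $V_{t+1}(x)$ to the $0$-small 0-chains on $N_{t+1}(x)$, with $\eps\sigma_x=\mathrm{id}$ and $\sigma_x(m)=m\cdot x$ for $m\in V_x$. Then $f$ is the sum over the edges $e=xy$ of the relations $\sigma_x(c_e)+\sigma_y(c_e)$.

\medskip
For the rest of this section and the next, $M$ is quasiconvex.

\begin{Lem}\label{neck}
\begin{enumerate}
\item Given $\lambda,s$, there is a $t$ such that
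$$V_s(A)\cap V_s(B)\subset V(N_t(A)\cap N_t(B))$$
whenever $A\cup B$ is $\lambda$-quasiconvex.
\item Given $s$, there is a $b=b(s)$ such that $V_s(A)\cap V_s(B)\subset V_b(x)$ whenever $(u|v)_x\le4\kappa$ for all $u\in A$, $v\in B$.
\item The stabilizer $G_m$ of any $m\in M$ is quasiconvex, and has finitely many orbits in each set $\{x: m\in V_b(x)\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $m=\eps(f)=\eps(f')$, where $f,f'$ are $s$-small and supported in $A,B$ respectively. Then $f+f'=\partial c$, with $c$ $r$-small and supported in $N_r(A\cup B)$, for some $r=r(\lambda,s)\geq s$. Add up the coefficients over $N_r(A)$. This expresses $m$ as a sum of coefficients of $f'$ on $B\cap N_r(A)$ and of coefficients of $c$ on edges leaving $N_r(A)$. Such an edge ends in $N_r(B)$, so $t=2r+1$ works.

(2) Enlarge $A$ and $B$ by adding geodesics from $x$ to their points. The bound on Gromov products persists, and the union is now $\delta$-quasiconvex. Apply (1), and note that $N_t(A)\cap N_t(B)\subset N_{2t+4\kappa}(x)$.

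(3) There are finitely many $G$-orbits of pairs $(x,m')$ with $m'\in V_b(x)$, which gives the second claim. Suppose that $m\in V_s(o)$ and $g\in G_m$. By (2), $m\in V_{b(s)}(x)$ for all $x\in[o,go]$. So these geodesics stay a bounded distance from $G_mo$.
\end{proof}

\begin{Lem}\label{retract}
Let $Y$ be a core for $C$. For each $r$ there are $s\ge r$ and a $C$-homomorphism $\alpha:M\to V_s(Y)$ which is the identity on $V_r(Y)$.
\end{Lem}

\begin{proof}
For each vertex outside $Y$ choose, $C$-equivariantly, a neighbor closer to $Y$. Following these choices defines a nearest point projection $\pi$. Each point of the fiber $F_y=\pi^{-1}(y)$ is joined to $y$ by a geodesic in $F_y$. Let $O_1,\dots,O_n$ be the $C$-orbits in $Y$, and put $\Omega_j=Y\cup\pi^{-1}(O_1\cup\dots\cup O_j)$. These sets are $4\delta$-quasiconvex, $\Omega_0=Y$, and $\Omega_n=\Gamma$. It suffices to find, for all $j\geq1$ and $r$, some $r'\geq r$ and a $C$-homomorphism $V_r(\Omega_j)\to V_{r'}(\Omega_{j-1})$ which is the identity on $V_r(\Omega_{j-1})$. We then compose these maps.

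Elements of $V_r(\Omega_j)$ have the form $m+\sum_{y\in O_j}m_y$, with $m\in V_r(\Omega_{j-1})$ and $m_y\in V_r(F_y)$. Suppose such a sum vanishes. Apply Lemma \ref{neck}(1) with $A=F_y$, and with $B$ the union of $\Omega_{j-1}$ and the other fibers over $O_j$. Distinct points of $O_j$ are more than $\kappa$ apart, so by (P2) a vertex within $t$ of two of these fibers is within $2t+\kappa$ of $Y$. Thus every $m_y$ lies in $V_{r'}(\Omega_{j-1})$, where $r'=\max(r,2t+\kappa)$.

As $C$ acts freely on $O_j$, we can equivariantly choose linear projections $p_y$ of $V_r(F_y)$ onto $V_r(F_y)\cap V_{r'}(\Omega_{j-1})$. By the previous paragraph, the map $m+\sum m_y\mapsto m+\sum p_y(m_y)$ is well defined.
\end{proof}

The next lemma is a linear form of ping-pong; compare Gitik \cite{Gi}, and the farthest point argument of Delzant \cite{D}. Let $Y$ be a sparse core for $C$. Call a $C$-submodule $K\subset V_s(Y)$ {\it $s$-deep} if $K\cap V_{b(s)}(x)=0$ for all $x\in\partial Y$. We write $GK$ for the $G$-submodule generated by $K$.

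\begin{Lem}\label{ping}
Let $Y_0$ be convex, and let $Y_i=g_iY$, $1\le i\le n$, be distinct translates of a sparse core. Suppose $m_0+\dots+m_n=0$, where $m_i\in V_s(Y_i)$.
\begin{enumerate}
\item If $d(Y_0,Y_1)=\max_i d(Y_0,Y_i)\ge\Delta$, then $m_1\in V_{b(s)}(x)$ for some $x\in\partial Y_1$.
\item If $K$ is $s$-deep, and $m_i\in g_iK$ whenever $d(Y_0,Y_i)\ge\Delta$, then all of these $m_i$ vanish. In particular, $GK\cap V_s(Y)=K$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $o\in Y_0$ and $x\in Y_1$ realize $d(Y_0,Y_1)$, and let $\pi$ be a nearest point projection to $Y_1$ with $\pi o=x$. For $i\ne1$, geodesics between points of $Y_i$ miss $N_\kappa(Y_1)$. So does a shortest geodesic from $Y_0$ to $Y_i$, for otherwise its length would be at least $d(Y_0,Y_1)+\Delta-2\kappa$. By (P2), $d(\pi u,x)\le3\kappa$ for all $u\in Y_i$. By (P1), $(y|u)_x\le4\kappa$ for all $y\in Y_1$. Lemma \ref{neck}(2) now gives (1).

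For (2), discard the vanishing terms and apply (1) to a translate farthest from $Y_0$. The last assertion is the case $Y_0=Y$.
\end{proof}

We want to make $V_r(Y)$ finite without leaving the class of quasiconvex modules. It is not clear that a quotient of $M$ will do, so we also add generators, using the map $\alpha$.

\begin{Prop}\label{surgery}
Let $Y$ be a sparse core for $C$.
\begin{enumerate}
\item For each $r$ there is an $s\ge r$ with the following property. If $K$ is $s$-deep and of finite codimension in $V_s(Y)$, there is a homomorphism $q$ from $M$ to a quasiconvex $kG$-module with $K\cap V_r(Y)\subset\ker q\subset GK$.
\item If $K$ is finite and $0$-deep, then $M/GK$ is quasiconvex.
\end{enumerate}
\end{Prop}

\begin{proof}
We define a $C$-homomorphism $\theta:M\to J$ and a finitely generated submodule $J^0\subset J$. In case (1), take $s$ and $\alpha$ from Lemma \ref{retract}, let $E=V_s(Y)/K$, and put
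$$J=E\oplus M,\qquad J^0=E\oplus V_s(Y),\qquad\theta(m)=(\alpha m+K,\ m-\alpha m).$$
In case (2), let $s=0$, let $\theta$ be the quotient map to $J=M/K$, and put $J^0=0$. In both cases
$$\ker\theta\subset K,\qquad J=\theta(M)+J^0,\qquad\theta^{-1}(J^0)\subset V_s(Y).$$
Let $g_i$, $i\geq 1$, represent the cosets in $G/C$. Put $Y_i=g_iY$, write $kG\otimes_{kC}J=\bigoplus_i g_iJ$, and let $\theta_i=g_i\theta g_i^{-1}:M\to g_iJ$. Define $M'$ to be the quotient of $M\oplus\bigoplus_i g_iJ$ in which $m$ is identified with $\theta_i(m)$ for all $m$ and $i$. The natural map $q:M\to M'$ has kernel $G\ker\theta$. This gives the inclusions in (1), while in case (2) we have $M'=M/GK$. It remains to show that $M'$ is quasiconvex.

Choose an equivariant family of finite subspaces $J_y$, $y\in Y$, spanning $J^0$. Translate it to the disjoint sets $Y_i$, and put $J_x=0$ elsewhere. The images of the spaces $V_x\oplus J_x$ form a gauge on $M'$. Consider a $0$-small relation in $M'$ with support $S$, and put $Y_0=\Hull S$. In what follows, ``near'' and ``uniformly'' refer to bounds independent of this relation.

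Lift the relation to $f+\sum f_i$, where $f$ is a $0$-small chain on $S$ with coefficients in $M$, and $f_i$ is a chain on $S\cap Y_i$ with coefficients in the $J_x$. By the definition of $M'$ there are $m_i\in M$, almost all zero, with
$$\eps(f)=\sum m_i,\qquad\eps(f_i)=\theta_i(m_i).$$
Hence $m_i\in V_s(Y_i)$, and $m_i\in g_iK$ if $Y_i$ misses $S$. By Lemma \ref{ping}(2), both $m_i$ and $f_i$ vanish unless $i$ belongs to $I=\{i\geq1:d(Y_0,Y_i)<\Delta\}$.

The union of $Y_0$ and the $Y_i$, $i\in I$, is uniformly quasiconvex. By Lemma \ref{neck}(1), we can write $m_i=\eps(h_i)$, where $h_i$ is $0$-small and each point of its support is near $Y_i$ and also near $Y_0$ or another $Y_j$, $j\in I$. We claim that it is near $Y_0$ in either case. Let $\pi$ be a nearest point projection to $Y_i$. A point near both $Y_i$ and $Y_j$ is near $\pi(Y_j)$, which has diameter at most $\kappa$ by (P2). Choose $y\in Y_i$ and $u\in Y_j$ within $\Delta$ of $Y_0$. By (P1), $\pi u$ is near $[y,u]$, and this geodesic stays near $Y_0$. This proves the claim.

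In $M'$ we have $h_i=\theta_ih_i$, so our relation equals
$$\Big(f+\sum_{i\in I}h_i\Big)+\sum_{i\in I}(f_i+\theta_ih_i).$$
The first term is a $0$-small relation in $M$ supported near $Y_0$, so it bounds a uniformly small chain near $Y_0$. Each remaining term is a relation in $g_iJ$, supported near both $Y_i$ and $Y_0$. Translate so that $g_i=1$.

In case (1), the $M$-component of this term is uniformly small, because $\theta$ and the $J_y$ are equivariant and $C$ has finitely many orbits near $Y$. We fill this component using the quasiconvexity of $M$, and fill the $E$-component along geodesics. In case (2), we add $m_i\in K$ to one coefficient of $h_i$. This gives a relation in $M$, uniformly small because $K$ is finite and $C$-invariant, and we fill it in $M$.

In both cases the filling lies near $Y$ and near $Y_0$. Up to the action of $C$, its pairs (edge, coefficient) come from a finite list independent of the relation. So it is uniformly small in $M'$. A sum of $t$-small chains is $t$-small, and the proposition follows.
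\end{proof}

A module is {\it residually finite} if each non-zero element survives in a finite quotient module. This can be checked after restricting to a subgroup of finite index.

\begin{Thm}[Residual finiteness]\label{rf}
Every quasiconvex $kG$-module is residually finite.
\end{Thm}

\begin{proof}
Say that a quasiconvex subgroup $A$ has property (R) if, for every $G'$ of finite index in $G$, all finitely generated $(A\cap G')$-submodules of quasiconvex $kG'$-modules are residually finite. The trivial group has (R). We will show that $A$ has (R) if it acts cocompactly, without inversions, on a tree $T$ whose vertex and edge stabilizers are quasiconvex and have (R).

This suffices. Indeed, let $Q'\to Q$ be a local isometry from a compact connected cube complex, which is then special. Cutting along a hyperplane splits $\pi_1Q'$, and the vertex and edge groups come from local isometries of complexes with fewer cubes. By induction $\pi_1Q'$ has (R), and we take $Q'=Q$.

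Choose cores $Y_e$ for the edge stabilizers, equivariantly. We may shrink $G'$ to a normal subgroup of $G$ in which all the $Y_e$ are sparse. We now write $G,A$ for $G',A\cap G'$. Let $P\subset M$ be a finitely generated $A$-submodule, and let $0\ne m\in P$. We may assume $P=V(Y)$ for a core $Y$ of $A$.

\medskip
\noindent{\bf Step 1: a tree of modules.} There is a $t$ such that $0$-small relations on $Y$ bound $t$-small chains in the subgraph spanned by $N_t(Y)$. Choose an $A$-equivariant map $\tau$ from this subgraph to $T$, sending vertices to vertices and edges to geodesics. For a vertex or edge $\sigma$ of $T$, let $P_\sigma$ be the sum of the $V_t(c)$ over the cells $c$ with $\sigma\subset\tau(c)$. This is a finitely generated $A_\sigma$-submodule of $M$, and $P_e\subset P_v$ if $v$ is an endpoint of $e$. Put
$$H_0(T;P_\bullet)=\operatorname{coker}\Big(\bigoplus_eP_e\to\bigoplus_vP_v\Big).$$
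By the choice of $t$, sending $V_y$ into the summand $P_{\tau(y)}$ defines an $A$-homomorphism $P\to H_0(T;P_\bullet)$. Its composite with the sum map to $M$ is the inclusion.

\medskip
\noindent{\bf Step 2: finite edge modules.} Fix an edge $e$. Choose $r$ such that $V_r(Y_e)$ contains $P_e$ and $m$, and take $s$ from Proposition \ref{surgery}(1). Since $A_e$ has (R), there is an $s$-deep submodule $K$ of finite codimension in $V_s(Y_e)$ with $m\notin K$. We obtain a map from $M$ to a quasiconvex module in which $P_e$ has finite image. By Lemma \ref{ping}(2), $m$ survives.

Repeat this in the new module for the next $A$-orbit of edges, and so on. Neither the group nor the cores change. After finitely many steps we have a map $q$ to a quasiconvex module with $q(m)\ne0$ and all $q(P_e)$ finite. Replace each $P_\sigma$ by $q(P_\sigma)$. The image of $m$ in $H_0(T;P_\bullet)$ is still non-zero, as it maps to $q(m)$.

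\medskip
\noindent{\bf Step 3: finite vertex modules.} Represent this image by a 0-chain $z$ on a finite subtree $T_0$. On a tree whose edge modules inject into its vertex modules, a 1-chain with boundary supported in a subtree is itself supported in that subtree. So the fact that $z$ does not bound depends only on the $P_e$ with $e\subset T_0$, and on the finite subspaces which they span together with $z_v$ at each $v\in T_0$.

Since $A_v$ has (R), we can equivariantly choose finite quotients $E_v$ of the $P_v$ in which these subspaces, and each incident $P_e$, embed. Put $E_e=P_e$. By (S2) there is a normal subgroup $U$ of finite index in $A$ such that each $U\cap A_v$ acts trivially on $E_v$ and $T_0$ embeds in $U\backslash T$. Let $U_0$ be generated by the groups $U\cap A_v$. Then $U_0\backslash T$ is a tree on which $F=U/U_0$ acts freely and cocompactly, and $E_\bullet$ descends to it. Thus $m$ survives in $H_0(U_0\backslash T;E_\bullet)$, which is a finitely presented module over the free group $F$.

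\medskip
\noindent{\bf Step 4: free groups.} Such a module is residually finite, by the linear version of M.~Hall's argument. Let $W$ be the span of the images of the module generators under words of length at most $\ell$. For each basis element $a$ of $F$, extend $a:W\cap a^{-1}W\to W$ to an automorphism of $W$. Words of length at most $\ell$ act on the generators as before. For large $\ell$ the defining relations therefore hold in $W$, and the resulting homomorphism to $W$ does not kill the given element.
\end{proof}

\section{Fixed vectors in the completion.}

The completion of $M$ is the compact $\wh G$-module $\wh M=\varprojlim M_U$, where $U$ runs over the normal subgroups of finite index and $M_U$ denotes the coinvariants. It is unchanged by passing to a subgroup of finite index. By Theorem \ref{rf}, $M\subset\wh M$. Bars denote closures, and $\mZ_2$ is the group of 2-adic integers.

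\begin{Prop}\label{orbit}
Suppose $\gamma m=m'$, where $m,m'\in M$ and $\gamma\in\wh G$. Then $\gamma$ is a limit of elements $g\in G$ with $gm=m'$.
\end{Prop}

\begin{proof}
It suffices to find one such $g$. Indeed, given $U$ of finite index, we can write $\gamma=g_0\gamma'$ with $g_0\in G$ and $\gamma'\in\ol U$, and apply this to $U$ and the equation $\gamma'm=g_0^{-1}m'$.

Assume $m\neq0$, and put $C=G_m$ and $K=\{0,m\}$. By Lemma \ref{neck}(3), $K$ is $0$-deep for a large enough core $Y$ of $C$. Choose a ball $Y_0$, of radius $\rho$ say, with $m'\in V(Y_0)$. Choose $G'\supset C$ of finite index such that distinct $G'$-translates of $Y$ are more than $2\Delta+2\rho$ apart. Write $\gamma=g_0\gamma'$ with $g_0\in G$ and $\gamma'\in\ol{G'}$.

By Proposition \ref{surgery}(2) and Theorem \ref{rf}, $M/G'K$ is residually finite. Hence $g_0^{-1}m'=\gamma'm$ lies in $G'K$, and is a sum of vectors $g_im$ over distinct cosets $g_iC\subset G'$. By Lemma \ref{ping}(2), every $g_iY$ comes within $\Delta$ of the ball $g_0^{-1}Y_0$. So there is exactly one term.
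\end{proof}

The following is an analogue for modules of the theorem of Wilton and Zalesskii \cite{WZ1} that malnormality passes to closures.

\begin{Prop}\label{meet}
Let $Y$ be a sparse core for $C$, let $P=V_r(Y)$, and let $\gamma\in\wh G-\ol C$. Then every element of $\ol P\cap\gamma\ol P$ is a $\wh G$-translate of an element of $M$.
\end{Prop}

\begin{proof}
Let $\xi=\gamma\xi'$ with $\xi,\xi'\in\ol P$. Take $s$ from Proposition \ref{surgery}(1), and put $b=b(s)$. Let $L\subset M$ be a submodule of finite codimension which meets every $V_b(x)$ trivially. By Theorem \ref{rf}, all sufficiently small submodules of finite codimension do so. Then $K=L\cap V_s(Y)$ is $s$-deep. Let $q$ be the map given by Proposition \ref{surgery}(1).

Choose $m,m'\in P$ congruent to $\xi,\xi'$ modulo $\ol{L\cap P}$. Since $q$ kills $L\cap P$, we have $q(m)=\gamma q(m')$. By Proposition \ref{orbit}, $m+gm'\in GK$ for some $g\in G-C$. We thus have an equation $\sum m_i=0$, with $m_i\in V_s(Y_i)$ for distinct translates $Y_i$ of $Y$. The term belonging to $Y$ is congruent to $m$ modulo $L$, and all terms other than those of $Y$ and $gY$ lie in $L$.

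Suppose the term of $Y$ is non-zero. Apply Lemma \ref{ping}(1) with $Y_0=gY$. A non-zero term farthest from $gY$ lies in some $V_b(x)$, hence not in $L$, so it is the term of $Y$. In all cases, then, $\xi\in\Theta+\ol L$, where $\Theta$ is the union of the $\wh G$-translates of the $V_b(x)$. Since $\Theta$ is compact and $L$ is arbitrarily small, $\xi\in\Theta$.
\end{proof}

We also need a variant of \cite[Lemma 2.2]{GJ}.

\begin{Lem}\label{induced}
Let $U$ be a finitely generated group, and $J$ a finitely generated $kU$-module induced from a subgroup $B$. If a closed subgroup $Z\cong\mZ_2$ of $\wh U$ acts freely on $\wh U/\ol B$, then $Z$ fixes no non-zero element of $\wh J$.
\end{Lem}

\begin{proof}
Let $\xi$ be fixed, let $U_1$ be normal of finite index, and let $z$ generate $Z\cap\ol{U_1}$. By compactness, $z$ has no fixed point on $U/U_2B$ for some normal $U_2\subset U_1$ of finite index. Its orbits there have even size. The module $J_{U_2}$ is graded by $U/U_2B$. Along a $z$-orbit, the components of the image of $\xi$ are $z$-translates of one another, so they have the same image in $J_{U_1}$ and cancel in pairs. Hence $\xi$ vanishes in every $J_{U_1}$.
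\end{proof}

\begin{Thm}[Fixed vectors]\label{fixed}
If $\xi\in\wh M$ is fixed by a closed subgroup $Z\cong\mZ_2$ of $\wh G$, then $\xi$ is a $\wh G$-translate of an element of $M$.
\end{Thm}

\begin{proof}
For each hyperplane $W$ of the universal cover choose, equivariantly, a core $Y_W$ for its stabilizer $G_W$ which contains the endpoints of all edges dual to $W$. After passing to a normal subgroup of finite index, all these cores are sparse. Let $r$ be the bound on diameters in Fact 2. Call $W$ {\it transverse} if $Z$ is not conjugate in $\wh G$ into $\ol{G_W}$. Let $\Theta$ be the union of the $\wh G$-translates of the spaces $\ol{V_r(Y_W)}$ with $W$ transverse. This is compact, as there are finitely many orbits of hyperplanes.

It suffices to show that $\xi\in\Theta$. For then some translate of $\xi$ lies in $\ol{V_r(Y_W)}$ and is fixed by an element outside $\ol{G_W}$, and Proposition \ref{meet} applies. By compactness, we need only show that $\xi$ and some element of $\Theta$ have the same image in $M_U$, for any given normal subgroup $U$ of finite index.

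Put $Z'=Z\cap\ol U$. Applying (S1) to the cover of $Q$ with group $U$ gives an embedding $\wh U\subset\wh R$, with $R$ a right-angled Artin group. For a generator $w$ of $R$, let $R_w$ be the subgroup generated by the others, and let $\rho_w:\wh R\to\wh R_w$ be the retraction killing $w$. We claim that, for some $w$, the group $Z'$ meets every conjugate of $\wh R_w$ trivially. Otherwise, since non-trivial closed subgroups of $\mZ_2$ are open, some $z\ne1$ is conjugate into every $\wh R_w$. Then each $\rho_w$ maps the conjugacy class of $z$ into itself. But the composite of all the $\rho_w$ is trivial. This proves the claim.

Let $W$ be a lift of the hyperplane $w$, and cut $\Gamma$ along the edges dual to the $U$-translates of $W$. The stabilizer $B\le U$ of any component is conjugate into $R_w$, so $Z'$ acts freely on $\wh U/\ol B$. Since hyperplanes of $Q$ are embedded and two-sided, each group $U\cap G_{gW}$, $g\in G$, stabilizes a component. As $\wh G=\ol U\,G$, it follows that $W$ is transverse.

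Let $J$ be the quotient of $M$ by the $U$-submodule generated by $V_r(Y_W)$. A relation of diameter at most $r$ is supported either in one component or in the $U$-translates of $N_r(Y_W)$. So $J$ is the direct sum of the images of the spaces $V(\Omega)$, with $\Omega$ running over the components. That is, $J$ is a finite sum of modules induced from groups $B$ as above. By Lemma \ref{induced}, $\xi$ vanishes in $\wh J$. Hence its image in $M_U$ lies in the image of $V_r(Y_W)\subset\Theta$.
\end{proof}

\section{Topological rigidity.}

We now apply these results to cohomology. The first step uses the local connectedness of the boundary, in the manner of Bestvina and Mess \cite{BM}. Let $Q$, $G$, $\Gamma$ be as in Section 3. Let $C^i$ be the module of finitely supported cellular $k$-valued $i$-cochains on the universal cover of $Q$, with coboundary $\partial^*$.

\begin{Lem}\label{cochain}
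If $G$ is one-ended, then $M=C^2/\partial^*C^1$ is quasiconvex.
\end{Lem}

\begin{proof}
Let $V_x$ be spanned by the classes of the squares containing $x$. Lift a $0$-small relation $f$ with support $S$ to a 0-chain $\tilde f$ whose coefficient at each $x\in S$ is a sum of squares containing $x$. Then $\eps(\tilde f)=\partial^*a$ for some $a\in C^1$. Put $Y_0=\Hull S$. We claim that $a$ can be chosen with support in $N_t(Y_0)$. Here $t$, and all constants below, depend only on $Q$.

Assume the claim. For each edge $e$ in the support of $a$, add $\partial^*e$ to the coefficient of $\tilde f$ at an endpoint of $e$. The new chain still lifts $f$. In it each square occurs an even number of times, and only at its own corners. Joining these occurrences along the boundary of the square gives the required filling.

To prove the claim, write $a[x,\eta)$ for the sum of $a$ along a geodesic ray from $x$ to $\eta\in\partial G$. The cochain $a$ has finite support, and vanishes on any short loop far from $Y_0$. Call $\eta$ {\it clear from $x$} if all rays $[x,\eta)$ miss $N_c(Y_0)$. Cutting the region between fellow-travelling rays into short loops, we find a constant $c$ such that, if $\eta$ is clear from $x$, then for all choices of rays:
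\begin{itemize}
\item[(i)] $a[x,\zeta)=a[x,\eta)$ for all $\zeta$ in a neighborhood of $\eta$;
\item[(ii)] $a[x,\eta)+a[x',\eta)=a(xx')$ for each edge $xx'$.
\end{itemize}

Fix $o\in S$. Every vertex $x$ lies a bounded distance from a geodesic line, so we can choose $\eta_x\in\partial G$ with $(o|\eta_x)_x=O(1)$. Put $\varphi(x)=a[x,\eta_x)$. This function has finite support, since the ray stays at distance at least $d(o,x)-O(1)$ from $o$.

By local connectedness and cocompactness, for each $A$ there is a $B$ with the following property. Two boundary points whose Gromov product at a vertex $p$ is at least $B$ lie in a connected set in which all Gromov products at $p$ are at least $A$. Let $xx'$ be an edge far from $Y_0$. For $p\in[o,x]$ we have
$$(\eta_x|\eta_{x'})_p\ge d(p,x)-O(1),\qquad(o|\eta_x)_p=O(1).$$
Fix $A$ large compared with these error terms and $\delta$, and take $d(p,x)=B+O(1)$. Then $\eta_x$ and $\eta_{x'}$ lie in a connected set of points $\zeta$ with $(\eta_x|\zeta)_p\geq A$. By hyperbolicity these satisfy $(o|\zeta)_p=O(1)$, and hence $(o|\zeta)_x\le B+O(1)$.

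If a ray $[x,\zeta)$ to such a point contained some $z\in N_c(Y_0)$, then $x$ would lie a bounded distance from $[o,z]$, and hence from $Y_0$. So when $d(x,Y_0)$ exceeds a constant, all these $\zeta$ are clear from $x$. By (i) and connectedness, $a[x,\eta_x)=a[x,\eta_{x'})$. By (ii), $\varphi(x)+\varphi(x')=a(xx')$. Thus $a+\partial^*\varphi$ has the required support.
\end{proof}

For any $G\in\cH$, put
$$\Lambda=k[[\wh G]]=\varprojlim k[G/U],\qquad D=H^2(G;kG),\qquad\wh D=H^2(G;\Lambda).$$
Right multiplication on the coefficients gives actions of $G$ on $D$ and of $\wh G$ on $\wh D$, which we write on the left. The group $G$ has a finite classifying space and is good, so $H^i(G;\Lambda)=\varprojlim H^i(\wh G;k[G/U])$. Therefore {\it the $\wh G$-modules $H^1(G;\Lambda)$ and $\wh D$ depend only on the profinite group $\wh G$}.

\begin{Prop}\label{coh}
A group $G\in\cH$ is one-ended if and only if $H^1(G;\Lambda)=0$. In that case $D$ embeds in $\wh D$, and for every $n$:
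\begin{enumerate}
\item each element of $\wh D^n$ fixed by a copy of $\mZ_2$ in $\wh G$ is a $\wh G$-translate of an element of $D^n$;
\item if $\gamma m=m'$ with $m,m'\in D^n$ and $\gamma\in\wh G$, then $\gamma$ is a limit of elements $g\in G$ with $gm=m'$.
\end{enumerate}
\end{Prop}

\begin{proof}
If $G$ is not one-ended, then $G=\mZ$ or $G=A*B$ with $A,B$ infinite. In the first case $H^1(G;\Lambda)=k$. In the second, $\ol A$ and $\ol B$ contain copies of $\mZ_2$, so $\Lambda^A=\Lambda^B=0$ by Lemma \ref{induced}. The Mayer--Vietoris sequence then embeds $\Lambda$ in $H^1(G;\Lambda)$.

Let $G$ be one-ended. By Shapiro's lemma, the cohomology groups in question are unchanged on passing to a subgroup of finite index, and the assertions for that subgroup imply those for $G$. So assume $G=\pi_1Q$, and let $M$ be as in Lemma \ref{cochain}. The complexes $C^*$ and $\wh C^*$ compute $H^*(G;kG)$ and $H^*(G;\Lambda)$. Completion is right exact on finitely generated modules, so
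$$D=\ker(M\to C^3),\qquad\wh D=\ker(\wh M\to\wh C^3).$$
Thus $D=M\cap\wh D$. Assertions (1) and (2) follow from Theorem \ref{fixed} and Proposition \ref{orbit}, applied to $M^n$.

Put $L=\partial^*C^1$. Since $H^1(G;kG)=0$, the sequence $C^0\to C^1\to L\to0$ is exact, and so is its completion. For any submodule $L'$ of finite codimension in $L$, Fact 1 and Theorem \ref{rf} show that $C^2/L'$ is residually finite. So $L/L'$ embeds in a finite quotient of $C^2$. Hence $\wh L\to\wh C^2$ is injective, and $H^1(G;\Lambda)=0$.
\end{proof}

Now let $G\in\cH$ be one-ended and not a closed surface group. Our next task is to read the thick and surface vertices of $T_G$ from $D$. This takes the place of the study of separating pairs in \cite{L}.

\begin{Lem}\label{read}
For $h\ne1$, the space $D(h)$ of classes fixed by a positive power of $h$ has dimension $n(h)-1$. Moreover, there are equivariant bijections:
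\begin{enumerate}
\item $v\mapsto[v]$, from the surface vertices to the non-zero classes in $D$ with non-abelian stabilizer;
\item $u\mapsto D_u$, from the thick vertices to the maximal members of the family of subspaces of $D$ which have dimension at least two and non-trivial pointwise stabilizer.
\end{enumerate}
The valence of $u$ is $\dim D_u+1$, and $[v]\in D_u$ if and only if $u$ and $v$ are adjacent.
\end{Lem}

\begin{proof}
Realize $G\backslash T_G$ by a finite aspherical graph of spaces. Use circles and surfaces at the cyclic and surface vertices, and for each edge an annulus cut into a row of squares. Let $\tilde X$ be the universal cover, so that $D=H^2_c(\tilde X;k)$. Since $H^1(G;kG)=0$, the sequence
$$0\to kG\xrightarrow{\,h-1\,}kG\to k[G/\langle h\rangle]\to0$$
identifies the fixed space $D^h$ with $H^1_c(\langle h\rangle\backslash\tilde X;k)$. The inclusion $D^h\subset D^{h^j}$ corresponds to pullback. The kernel of $H^1_c\to H^1$ is the space of functions on the ends modulo constants, and pullback to the double cover kills $H^1(\langle h\rangle;k)$. Hence $\dim D(h)=n(h)-1$.

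For an edge $e$ of $T_G$, let $[e]\in D$ be the class of any one square in the corresponding strip. If $h$ fixes $e$, this class corresponds to the characteristic function of the ends on one side of the strip. Let $u$ be a cyclic vertex, let $h\neq 1$ fix all edges at $u$, and put $D_u=D(h)$. The regions beyond these edges have disjoint unbounded images in $\langle h\rangle\backslash\tilde X$, which cover it up to a compact set. So the only linear relation among the classes $[e]$ at $u$ is that their sum is zero. In particular they are non-zero, and by Theorem \ref{jsj}(3) they span $D_u$.

At a surface vertex $v$, all 2-cells of the vertex space and of the adjacent strips are cohomologous. Their common class $[v]$ is non-zero, is fixed by $G_v$, and lies in $D_u$ for each neighbor $u$ of $v$.

Let $A$ be a finitely generated non-abelian group fixing a class $m\ne0$. Every $h\neq 1$ in $A$ has $n(h)\ge2$, so is elliptic. By Serre's lemma $A$ fixes a vertex $v$, which is unique since edge groups are cyclic. Being non-elementary, $A$ contains infinitely many elements no two of which have non-zero powers conjugate in $G$. So some $h\in A$ fixes no edge. By Theorem \ref{jsj}(3), $v$ is a surface vertex and $D(h)=\{0,[v]\}$. Thus $m=[v]$. If also $m=[v']$, then taking $A=\langle G_v,G_{v'}\rangle$ shows that $v=v'$. This proves (1).

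It follows that the stabilizer of $[v]$ is $G_v$. If $[v]\in D_u$, a non-trivial element fixes both $u$ and $v$. It fixes no other cyclic vertex, so $u$ and $v$ are adjacent. Finally, each subspace in the family in (2) lies in some $D_u$ with $u$ thick. For $u\ne u'$, a non-zero class in $D_u\cap D_{u'}$ has non-abelian stabilizer, so is the class of a common neighbor. Hence $\dim(D_u\cap D_{u'})\le1$, which proves (2).
\end{proof}

Define a bipartite graph $\wh\cT$, depending only on $\wh G$, as follows. Its vertices of the first kind are the non-zero elements of $\wh D$ whose stabilizer is non-abelian and contains a copy of $\mZ_2$. Those of the second kind are the maximal members of the family of finite subspaces of $\wh D$ which have dimension at least two and are fixed pointwise by a copy of $\mZ_2$. Adjacency is membership. Let $\cT_G$ be the subgraph of $T_G$ spanned by the thick and surface vertices.

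\begin{Cor}\label{graph}
The graph $\cT_G$ embeds in $\wh\cT$ and induces an isomorphism $G\backslash\cT_G\cong\wh G\backslash\wh\cT$. The stabilizer in $\wh G$ of a vertex or edge of $\cT_G$ is the closure of its stabilizer in $G$. A thick vertex has the same neighbors in both graphs.
\end{Cor}

\begin{proof}
Apply Proposition \ref{coh} to ordered bases of finite subspaces. By part (2), the pointwise and setwise stabilizers in $\wh G$ of a finite subspace of $D$, with or without a marked vector, are the closures of those in $G$. Also, two such objects in the same $\wh G$-orbit are in the same $G$-orbit. The closure of a non-trivial subgroup of $G$ contains $\mZ_2$. So by part (1) and Lemma \ref{read}, the vertices of the first kind are exactly the translates of the $[v]$, and those lying in $D$ are the $[v]$ themselves.

Likewise, every member of the second family lies in a translate of some $D_u$. If $\gamma D_u\subset D_{u'}$, then $\gamma D_u=gD_u$ for some $g\in G$, so the inclusion is an equality. Hence the vertices of the second kind are exactly the translates of the $D_u$. Lemma \ref{read} now identifies the edges.
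\end{proof}

\begin{proof}[Proof of Corollary \ref{split}]
The first assertion is in Proposition \ref{coh}. By Theorem \ref{jsj} and Lemma \ref{read}, a one-ended $G\in\cH$ splits over $\mZ$ if and only if a non-zero class in $D$ has non-trivial stabilizer. (For closed surface groups both conditions hold.) By Proposition \ref{coh}, this happens if and only if a copy of $\mZ_2$ fixes a non-zero class in $\wh D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
We may assume $G\neq 1$, so $H\in\cH$ by Lemma \ref{hyp}. Suppose $G$ is free and $H$ is not. Then $H$ has a one-ended free factor $A\in\cH$, and $\wh A\le\wh G$ has cohomological dimension at most one. By goodness, $H^1(A;-)$ is right exact on finite modules. So $H^1(A;k[[\wh A]])$ surjects onto $H^1(A;k[A/U])=H^1(U;k)$ for all $U$ of finite index. Since $A$ has a finite quotient of even order, one of these groups is non-zero. This contradicts Proposition \ref{coh}.

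If $G$ is a closed surface group, then $H$ is one-ended and $\wh D=k$. By Proposition \ref{coh}(1), $H$ fixes a non-zero class in $H^2(H;kH)$. Were $H$ not a closed surface group, Lemma \ref{read} would make it the stabilizer of a surface vertex, and hence free, which it is not. In both cases the abelianization now shows that $H\cong G$.
\end{proof}

We are ready to prove the main result. The comparison of boundary classes at the end is in the spirit of Wilkes' treatment of graph manifolds \cite{Wk}.

\begin{proof}[Proof of Theorem \ref{top}]
Put $G=\pi_1X$, and identify $\wh G$ with $\wh H$. By Lemma \ref{hyp} and Proposition \ref{coh}, $H$ is a one-ended member of $\cH$. It is not a closed surface group, since $\dim\wh D\ge2$. So both $T_G=\cT_G$ and $\cT_H$ lie in $\wh\cT$, as described in Corollary \ref{graph}.

We first show that $\cT_H=T_H$. Looking at $T_G$, we see that each vertex of $\wh\cT$ of the second kind, of dimension $n-1$, has $n$ neighbors. Hence all neighbors of a thick vertex of $T_H$ are surface vertices.

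Next, the isomorphism of quotient graphs matches the chambers $\Sigma$ of $X$ with the surfaces $\Sigma'$ in $H\backslash T_H$. It matches the boundary components $\beta$ of $\Sigma$ with distinct boundary components $\beta'$ of $\Sigma'$. Comparing stabilizers gives an isomorphism $\wh{\pi_1\Sigma}\to\wh{\pi_1\Sigma'}$ which takes the closure of $\pi_1\beta$ to a conjugate of the closure of $\pi_1\beta'$. Abelianizing, we obtain an isomorphism
\begin{equation}\label{ab}
H_1(\Sigma;\wh\mZ)\to H_1(\Sigma';\wh\mZ),\qquad[\beta]\mapsto\lambda_\beta[\beta'],\quad\lambda_\beta\in\wh\mZ^\times.
\end{equation}
Modulo 2, the $[\beta]$ add up to zero, and hence so do the $[\beta']$. No non-empty proper set of boundary components of $\Sigma'$ has this property. So the $\beta'$ exhaust $\partial\Sigma'$. The non-empty subgraph $\cT_H$ therefore contains all neighbors of its vertices, and equals $T_H$.

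Thus $H$ is the fundamental group of a surface amalgam. Let $X'$ be any such amalgam. Its Bass--Serre tree is $T_H$, so the above matches the circles, chambers and boundary components of $X$ with those of $X'$. Corresponding attaching maps have the same degree, namely the index of an edge stabilizer in a vertex stabilizer of $\wh\cT$. Dividing (\ref{ab}) by the boundary classes shows that the closed surfaces obtained by capping off $\Sigma$ and $\Sigma'$ have the same homology. So $\Sigma$ and $\Sigma'$ are homeomorphic.

It remains to deal with orientations. Orient all branching circles, and orient each boundary component so that its attaching map preserves orientation. Let $c,c'$ be corresponding circles. The stabilizer of a vertex of $\wh\cT$ over them is isomorphic to $\wh\mZ$. Since it is abelian, each of $c$ and $c'$ determines a generator of it, equivariantly along the orbit. The two generators differ by a unit $\lambda_c$, and $\lambda_\beta=\lambda_c$ for every $\beta$ attached to $c$. Reversing $c'$ where necessary, we arrange that $\lambda_c\equiv1\pmod3$ for all $c$.

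Suppose $\Sigma$ is orientable. Orient $\Sigma$ and $\Sigma'$, and let $\epsilon_\beta,\epsilon_{\beta'}=\pm1$ compare the induced boundary orientations with the chosen ones. Reducing (\ref{ab}) modulo 3 gives $\sum\epsilon_\beta[\beta']=0$ in $H_1(\Sigma';\mF_3)$. Up to scalars, the only relation among these classes is $\sum\epsilon_{\beta'}[\beta']=0$. So, after reversing $\Sigma'$ if necessary, $\epsilon_\beta=\epsilon_{\beta'}$ for all $\beta$. Hence there is a homeomorphism $\Sigma\to\Sigma'$ taking each oriented $\beta$ to the oriented $\beta'$. If $\Sigma$ is non-orientable, such a homeomorphism always exists, because one boundary component can be reversed by sliding it around a one-sided curve.

Finally, fix orientation-preserving homeomorphisms $c\to c'$. As the degrees agree, these lift to homeomorphisms $\beta\to\beta'$. Isotope the maps $\Sigma\to\Sigma'$ in collars so that they restrict to these lifts. They then fit together to give a homeomorphism $X\to X'$.
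\end{proof}

\section{Concluding remarks.}

Theorem \ref{top} produces a homeomorphism, but does not assert that it induces the given isomorphism of completions. Nor do we prove absolute profinite rigidity: the argument uses a quasiconvex hierarchy for the competing group $H$.

\medskip
\noindent{\bf Question:} Does Theorem \ref{diagram} hold for all finitely generated residually finite competitors?
\medskip

The corresponding question for free groups is Remeslennikov's open problem. In another direction, Corollary \ref{graph} recovers the thick and surface part of the JSJ decomposition of a one-ended group in $\cH$ from its completion. It says nothing about the rigid vertex groups.

\medskip
\noindent{\bf Question:} Does every isomorphism between the completions of two one-ended groups in $\cH$ match the closures of their rigid vertex groups, up to conjugacy?

\end{document}
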